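\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\POO}{(P\overline{\overline{\Omega}})}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\inte}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Right inverses and real analytic solvability]{Right inverses and real analytic solvability of differential operators on arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize geometrically the open sets $X\subsetneq\R^d$ on which a constant coefficient operator $P(D)$ has a continuous linear right inverse, and those on which it is surjective on the real analytic functions. In both cases, certain limits of rescalings of $P$ must have only real zeros along the normals of $X$, and the boundary distance must satisfy the minimum principle along bicharacteristic lines. If $X$ is a cylinder, the same problem must also be solvable on $\R^d$. Nothing is assumed about the characteristics of $P$, or about the convexity or regularity of $X$. For sets that are not cylinders, this also evaluates the condition $\POO$ for the distributional kernel of $P(D)$.
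\end{abstract}

\maketitle

\section{Introduction}

Two classical questions about a constant coefficient operator $P(D)$, $D=-i\partial$, on an open set $X\subseteq\R^d$ are whether it has a continuous linear right inverse on $\mathscr{E}(X)$ and whether it is surjective on the space $\mathscr{A}(X)$ of real analytic functions. The first was posed by L.~Schwartz, and the second goes back to De Giorgi and Cattabriga \cite{DGC}. Meise, Taylor and Vogt \cite{MTV} and Langenbruch \cite{L04} gave criteria for these properties in terms of shifted fundamental solutions which vanish, respectively are real analytic, on a prescribed compact set. Debrouwere and Kalmes \cite{DK} found a criterion of the same kind for the condition $\POO$ on the kernel $\mathscr{D}'_P(X)$, which governs the real analytic dependence of solutions on parameters \cite{Dom}. They asked for concrete conditions on $P$ and $X$ under which such fundamental solutions exist. The purpose of this paper is to give such conditions for all three properties.

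For convex $X$, the first two properties are equivalent to Phragm\'en--Lindel\"of conditions on algebraic varieties \cite{MTV,H73}. Braun, Meise and Taylor evaluated these conditions for $X=\R^d$ in low dimensions by means of limit varieties \cite{BMT03,BMT04,BMT06}. This approach does not extend to non-convex sets, where much less is known. On a bounded set with $C^1$-boundary, a right inverse can exist only if $P$ is hyperbolic in every non-characteristic direction \cite{MTV}. Kawai \cite{Kaw} and Kaneko \cite{Kan} gave sufficient conditions for real analytic solvability of locally hyperbolic operators. Langenbruch \cite{L00} showed that surjectivity on $\mathscr{A}(X)$ forces each localization of the principal part to be hyperbolic with respect to each normal of $X$ that is non-characteristic for it. Even for surjectivity on $\mathscr{E}(X)$, geometric characterizations for $d\geq3$ are known only for special classes of operators; see \cite{CK}.

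To state the result, let $d\geq 2$ and let $P$ have degree $m\geq1$ and principal part $P_m$. Write $\|Q\|$ for the Euclidean norm of the coefficients of a polynomial $Q$, and put
\[
Q_{\xi,t}=\frac{Q(\xi+t\,\cdot\,)}{\|Q(\xi+t\,\cdot\,)\|},\qquad Q\neq0,\ \xi\in\R^d,\ t>0 .
\]
We use two sets of \emph{limit polynomials}:
\[
\cL(P)=\{\lim P_{\xi_j,t_j}\mid t_j\to\infty\},\qquad
\cL_a(P)=\{\lim (P_m)_{\xi_j,t_j}\mid |\xi_j|=1,\ t_j\to0\}.
\]
Set $d_X(x)=\dist(x,\R^d\setminus X)$ for $x\in\R^d$. A \emph{normal} of $X$ is a positive multiple of a vector $p-x$, where $x\in X$, $p\in\partial X$ and $|p-x|=d_X(x)$. We call $X$ a \emph{cylinder} if $X+\R v=X$ for some $v\neq0$. For $\cL=\cL(P)$ or $\cL=\cL_a(P)$ consider the following conditions.
\begin{itemize}
\item[(N)] For every $Q\in\cL$ and every normal $N$ of $X$, the polynomial $\tau\mapsto Q(\tau N)$ vanishes identically or has only real zeros.
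\item[(M)] If $w\in\R^d\setminus\{0\}$ and $\cL$ contains a multiple of $(w\cdot\zeta)^k$ for some $k\geq1$, then $\min_{[x,y]}d_X=\min\{d_X(x),d_X(y)\}$ for every segment $[x,y]\subseteq X$ parallel to $w$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $X\subseteq\R^d$ be open and non-empty.
\begin{itemize}
\item[(a)] If $X$ is not a cylinder, the following are equivalent.
\begin{itemize}
\item[(i)] $P(D)$ has a continuous linear right inverse on $\mathscr{E}(X)$, or equivalently on $\mathscr{D}'(X)$.
\item[(ii)] $P(D)$ is surjective on $\mathscr{D}'(X)$ and $\mathscr{D}'_P(X)$ satisfies $\POO$.
\item[(iii)] {\rm(N)} and {\rm(M)} hold for $\cL(P)$.
\end{itemize}
\item[(b)] If $X$ is not a cylinder, then $P(D):\mathscr{A}(X)\to\mathscr{A}(X)$ is surjective if and only if {\rm(N)} and {\rm(M)} hold for $\cL_a(P)$.
\item[(c)] Let $X$ be a cylinder. Then $P(D)$ has a continuous linear right inverse on $\mathscr{E}(X)$ if and only if it has one on $\mathscr{E}(\R^d)$ and {\rm(N)} and {\rm(M)} hold for $\cL(P)$. It is surjective on $\mathscr{A}(X)$ if and only if it is surjective on $\mathscr{A}(\R^d)$ and {\rm(N)} and {\rm(M)} hold for $\cL_a(P)$.
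\end{itemize}
\end{theorem}

Parts (a) and (b) apply in particular to all bounded open sets. The conditions on $\R^d$ in (c) are those characterized in \cite{MTV,H73}; we do not evaluate them further. Condition (N) extends the necessary conditions of \cite{MTV,L00} to characteristic normals and to all scales.

The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}. Its main part is an a priori estimate, obtained in Section \ref{sec:est} by a blow-up argument. A solution violating the estimate may double its logarithmic size over a very short distance while being spread over a long, curved part of the boundary. The covering lemma of Section \ref{sec:cover} provides an affine change of variables in which these two lengths are comparable. After this normalization, a Gaussian transform as in \cite{Sj} yields a plurisubharmonic limit function. Conditions (N) and (M) force its maximum to propagate along a half-line, which is impossible.

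In Section \ref{sec:cayley} we apply the theorem to Cayley's operator $\det(\partial/\partial x_{ij})$. It is not hyperbolic in any direction, and for $n\geq3$ it has multiple characteristics.

\begin{corollary}\label{cor:cayley}
Let $n\geq2$, let $P=\det$ on $\R^{n\times n}$, and let $X$ be a non-empty open set which is not a cylinder. Then $P(D)$ has a continuous linear right inverse on $\mathscr{E}(X)$ if and only if all normals of $X$ have rank one and $d_X$ satisfies the minimum principle on all segments in $X$ whose direction has rank one. For $n\geq3$ this is also equivalent to surjectivity on $\mathscr{A}(X)$. Both properties hold for $X=GL_n(\R)$ and all $n\geq2$.
\end{corollary}

\section{Limit polynomials, normals and fundamental solutions}

This section collects preliminary facts. We use the notation of \cite{H1,MV}, and $\cL$ stands for $\cL(P)$ or $\cL_a(P)$. Conditions (N) and (M) do not change if $P$ is replaced by $\check P=P(-\,\cdot\,)$. We shall therefore derive estimates for $P(D)$ and prove Theorem \ref{thm:main} for its transpose $\check P(D)$. The constants $c,C>0$ may change from line to line.

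\subsection{Limit polynomials}
The set $\cL$ is compact, semialgebraic, and invariant under the maps $Q\mapsto Q_{\xi,t}$. The function $\sup_\xi\dist(P_{\xi,t},\cL(P))$ is semialgebraic in $t$, and by compactness it tends to $0$ as $t\to\infty$. Hence it decays like a power of $t$; see \cite[Appendix A.2]{H2}. The same argument applies to $\cL_a(P)$. Thus, for some $\alpha>0$,
\begin{equation}\label{eq:rate}
\dist(P_{\xi,t},\cL(P))\leq Ct^{-\alpha},\qquad
\dist((P_m)_{\xi,t},\cL_a(P))\leq C(t/|\xi|)^{\alpha}.
\end{equation}
Similarly, if $\mathcal Q$ is an open ball of polynomials that meets $\cL(P)$, then for all large $t$ there is $\xi$ with $P_{\xi,t}\in\mathcal Q$ and $|\xi|\leq t^C$.

We say that $Q$ is \emph{real-rooted along} $N$ if, for every $\xi\in\R^d$, the polynomial $\tau\mapsto Q(\xi+\tau N)$ vanishes identically or has only real zeros. By Hurwitz's theorem this property passes to limits of $Q$ and $N$. Condition (N) says that every $Q\in\cL$ is real-rooted along every normal of $X$. For $\theta\in\R^d$ we write $Q^\theta=\lim_{t\to0}Q_{\theta,t}$. This is the normalized lowest order homogeneous part of $Q(\theta+\cdot\,)$. We put $\Lambda(Q)=\{h\in\R^d\mid h\cdot\nabla Q=0\}$.

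\begin{lemma}\label{lem:direction}
Let $R_j\to R$ be polynomials of degree at most $m$, let $N_j\to N\notin\Lambda(R)$, and let $R_j$ be real-rooted along $N_j$. Along a subsequence, there are $\theta_j\in\R^d$ and unit vectors $w_j\to w\in\Lambda(R)^\perp$ such that $R_j^{\theta_j}$ is a multiple of a positive power of $w_j\cdot\zeta$.
\end{lemma}

\begin{proof}
After a convergent sequence of linear changes of variables, $N_j=N=e_d$ and $\Lambda(R)$ is spanned by $e_1,\dots,e_l$ with $0\leq l<d$. Choose a cube $J\subset\R^{d-1}$ and a disc in $\C$ such that, for $\xi'\in\overline J$, the polynomial $R(\xi',\cdot\,)$ has zeros in the disc and none on its boundary. The same holds for $R_j$ if $j$ is large, and all these zeros are real. The smallest one, $\lambda_j(\xi')$, is continuous and semialgebraic. It converges uniformly to a function that is independent of $\xi_1,\dots,\xi_l$.

On any segment, $\lambda_j$ takes all but finitely many values at most $m$ times. Its variation is therefore at most $m$ times its oscillation, and so $\int_J|\partial_i\lambda_j|\to0$ for $i\leq l$. For almost every $\xi'$, the function $\lambda_j$ is analytic near $\xi'$, and near $\theta=(\xi',\lambda_j(\xi'))$ the polynomial $R_j$ is a unit times a power of $\zeta_d-\lambda_j(\zeta')$. Choose such points $\theta_j$ with $\partial_i\lambda_j\to0$ for $i\leq l$, and let $w_j$ be the unit vector in the direction $(-\nabla\lambda_j,1)$.
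\end{proof}

\subsection{Normals}
Let $F,O\subseteq\R^d$ be closed. We call $w\neq0$ an \emph{exit direction} for $(F,O)$ if, for each $x\in F$, one of the half-lines $x\pm[0,\infty)w$ lies in $F$, either entirely or up to a point of $O$.

\begin{lemma}\label{lem:normals}
Let $X\subsetneq\R^d$ be open.
\begin{itemize}
\item[(i)] If $\delta\geq0$ and $N\cdot y\leq\delta$ for all unit normals $N$, then $d_X(x+y)\geq d_X(x)-\delta$. In particular, $X$ is invariant under all translations orthogonal to its normals.
\item[(ii)] For $s>0$, every normal of $\{d_X>s\}$ is a normal of $X$.
\item[(iii)] Suppose that $d_X$ satisfies the minimum principle on the segments in $X$ parallel to $w$. If $|a|<s/2$, then $w$ is an exit direction for $(\{d_X\leq s\}+a,\R^d\setminus X)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Where $t\mapsto d_X(x+ty)$ is positive, its right derivative equals $-N\cdot y$ for some unit normal $N$.

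(ii) If the open ball $B(x,r)$ lies in $\{d_X>s\}$ and touches its boundary, then $B(x,r+s)$ lies in $X$ and touches $\partial X$ in the same direction.

(iii) Otherwise, some point $x$ with $d_X(x-a)\leq s$ lies on a segment $[x_-,x_+]\subset X$ parallel to $w$ with $d_X(x_\pm-a)>s$. By the minimum principle $d_X>s/2$ on this segment, so $[x_-,x_+]-a\subset X$. A second application gives $d_X(x-a)>s$, a contradiction.
\end{proof}

Convergence of closed sets is understood in the sense of Kuratowski, so every sequence has a convergent subsequence. If $F_j\to F$, then each normal of $\R^d\setminus F$ is a limit of normals of $\R^d\setminus F_j$. To see this, move $x$ towards $p$, so that $p$ becomes its only nearest point in $F$, and take nearest points in $F_j$. If also $O_j\to O$, then a non-zero limit of exit directions for $(F_j,O_j)$ is an exit direction for $(F,O)$.

\subsection{Shifted fundamental solutions}
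Below, $K,K',L$ denote compact subsets of $X$. By \cite[Section 2]{MTV} (see also \cite{W}), $\check P(D)$ has a continuous linear right inverse on $\mathscr{E}(X)$ if and only if it has one on $\mathscr{D}'(X)$. This holds if and only if for every $K$ there is $K'$ such that, for all $L$ and $x_0\in X\setminus K'$, some $E\in\mathscr{D}'(\R^d)$ satisfies $\check P(D)E=\delta_{x_0}$ near $L$ and vanishes near $K$. By the Hahn--Banach theorem, this is equivalent to
\begin{equation}\label{eq:E}
\forall K\,\exists K'\,\forall L,\ x_0\in X\setminus K'\ \exists k,C\ \forall v\in\mathscr{D}_L:\quad
|v(x_0)|\leq C\|P(D)v\|_{C^k(\R^d\setminus K)}.
\end{equation}
By \cite[Theorem 1.1(c)]{DK}, statement (ii) of Theorem \ref{thm:main}(a) for $\check P$ is equivalent to
\begin{equation}\label{eq:DK}
\begin{gathered}
\forall K\,\exists K'\,\forall L,\ x_0\in X\setminus K',\ l\in\mathbb N,\ s>0\ \exists k,C\ \forall\eps\in(0,1)\ \exists E\in\mathscr{D}'(\R^d):\\
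\check P(D)E=\delta_{x_0}\text{ near }L,\quad \|E\|_{C^l(K)}\leq\eps,\quad
|\langle E,\varphi\rangle|\leq C\eps^{-s}\|\varphi\|_{C^k}\ \ (\varphi\in\mathscr{D}_L).
\end{gathered}
\end{equation}
Here $E$ is of class $C^l$ near $K$. In particular, (i) implies (ii) for every $X$.

\section{A covering lemma}\label{sec:cover}

The cells in the following proof are variants of the Macbeath regions of convex geometry. Step 1 follows the covering technique of Ewald, Larman and Rogers \cite{ELR}.

\begin{lemma}\label{lem:cover}
Let $I\subset\R^d$ be an open cube centered at $0$ and let $B$ be a ball. There are $\kappa\in(0,1/2)$ and $C>0$ with the following property. Let $\phi:\R^d\to[0,\infty)$ be bounded and vanish outside $B$, let $F\subseteq\R^d$, and let $\tau>0$. Put
\[
G(a)=\sup_{x\in F}\phi(x+a),
\]
and assume that $\inf_IG>0$. Then there are $a\in I$ and an open symmetric convex set $V$ with $a+V\subseteq I$ such that, for $t=G(a)$:
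\begin{itemize}
\item[(i)] $G\leq2t$ on $a+V$;
\item[(ii)] $\{x\in F+a+V\mid\phi(x)\geq(1-\kappa)t\}$ is covered by $C$ translates of $V$;
\item[(iii)] $V$ contains the ball of radius $C^{-1}(1+|\log(t/\tau)|)^{-2}$ about $0$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose $\theta\in(0,1)$ and then $\kappa$ small, both depending only on $d$. Put $\mu=\kappa\inf_IG$. Among the convex functions $\beta\geq G$ on $I$, choose one whose integral exceeds the infimum by less than $\mu|I|/8$. Set $\beta=\infty$ outside $I$. For $c\in I$, let $\ell_c\leq\beta$ be affine with $\ell_c(c)=\beta(c)$, and put
\[
E_c=\{e\mid\beta(c+e)+\beta(c-e)<(2+\theta)\beta(c)\}.
\]
This set is open, symmetric and convex. We call $c+E_c$ a \emph{cell}. Convexity gives the following facts, in which $\ell$ is any affine minorant of $\beta$.
\begin{itemize}
\item[(C1)] For $e\in E_c$ and $|s|\leq1$ we have $|\beta(c+se)-\beta(c)|\leq2|s|\beta(c)$ and $(\beta-\ell_c)(c+e)<\theta\beta(c)$.
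\item[(C2)] If $\lambda\geq1$ and $(\beta-\ell)(c\pm e)\leq\lambda\theta\beta(c)$, then $e\in3\lambda E_c$.
\item[(C3)] If $(\beta-\ell)(a)+(\beta-\ell)(a')\leq\frac\theta4(\beta(a)+\beta(a'))$ for $a,a'\in I$, then $a$ and $a'$ lie in the cell of their midpoint.
\item[(C4)] If $a=c+e$ with $e\in E_c$, then $E_a\subseteq6E_c$.
\end{itemize}
For (C4), write $c\pm f/2$ as the midpoint of $a\pm f$ and $c-e$, where $f\in E_a$.

\emph{Step 1. Most points are central in every cell containing them.} If $c'\in c+\frac14E_c$, then $E_c\subseteq8E_{c'}$ by (C1) and (C2). Hence, if $c'\in c+\frac1{32}E_c$, we also have $E_{c'}\subseteq8E_c$. Choose a maximal family of points $c_i$ for which the sets $c_i+10^{-3}E_{c_i}$ are disjoint, and define the convex sets
\[
S_i=\{x\in c_i+65E_{c_i}\mid(\beta-\ell_{c_i})(x)\leq200\theta\beta(c_i)\},\qquad
S_i'=c_i+(1-400\theta)(S_i-c_i).
\]
For each $c$ there is $i$ with $E_c\subseteq64E_{c_i}$ and $c\in c_i+\frac14E_{c_i}$. By (C1) we have $|\ell_c-\ell_{c_i}|\leq\frac32\theta\beta(c_i)$ on $c+\frac1{128}E_c$. It follows that $c+E_c\subseteq S_i$. Since $\sum|S_i|\leq65000^d|I|$, we can fix $\theta$ so that $\sum|S_i\setminus S_i'|\leq|I|/4$.

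Call $a\in I$ \emph{central} if it lies in none of the sets $S_i\setminus S_i'$. Let $a$ be central, let $a\in c+E_c$, and let $i$ be as above. Then $a\in S_i'$. As $\ell_{c_i}\geq-200\theta\beta(c_i)$ on $S_i$, we get $\beta(a)\geq\ell_{c_i}(a)\geq200\theta\beta(c_i)$. Moreover $a+400\theta E_{c_i}\subseteq S_i$. By (C2), there is $C_0=C_0(d)$ such that
\begin{equation}\label{eq:central}
\beta(c)\leq C_0\beta(a),\qquad E_c\subseteq C_0E_a\qquad\text{whenever $a\in c+E_c$ is central.}
\end{equation}

\emph{Step 2. Most cells are not too thin.} Put $r(a)=c_0(1+|\log(\beta(a)/\tau)|)^{-2}$. Call $a$ \emph{regular} if $\beta(a\pm r(a)e_i)\leq2\beta(a)$ for all $i$. Suppose that this fails for the index $i$, and that $2^j\tau\leq\beta(a)<2^{j+1}\tau$. On the line $a+\R e_i$, the point $a$ is then within $Cc_0(1+|j|)^{-2}$ of an endpoint of the interval $\{\beta<2^{j+1}\tau\}$. Summing over $j\in\mathbb Z$, we see that the non-regular points have measure at most $|I|/4$ if $c_0=c_0(I)$ is small. For regular $a$, the set $E_a$ contains the points $\pm\theta r(a)e_i/3$.

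\emph{Step 3. Contact points.} Put $s_0=1/(8d+8)$. Call $a\in I$ \emph{supported} if there are $b\in I$ and $s\in[s_0,1]$ such that $a^*=sa+(1-s)b$ satisfies
\begin{equation}\label{eq:supported}
s\beta(a)+(1-s)\beta(b)\leq(1+\kappa)G(a^*).
\end{equation}
Every measurable set $A\subseteq I$ with $|A|\geq|I|/4$ contains a supported point. Indeed, add $\mu/8$ to the convex envelope of $\beta-\mu1_A$. The resulting function has integral at most $\int\beta-\mu|I|/8$, so it is smaller than $G$ at some point $a^*$. By Carath\'eodory's theorem, $a^*$ is a convex combination $\sum_{i=1}^{d+1}s_ia_i$ with
\[
\sum s_i\beta(a_i)-\mu\sum_{a_i\in A}s_i+\mu/8<G(a^*)\leq\sum s_i\beta(a_i).
\]
Hence some $a_i\in A$ has weight $s_i\geq s_0$, and this point is supported.

Call a point \emph{good} if it is central, regular and supported, and fix $a^*$ for each good $a$. From \eqref{eq:supported} we obtain $\beta(a^*)\leq(1+\kappa)G(a^*)$ and, for $\kappa\leq\theta/3$,
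\begin{equation}\label{eq:star}
s_0E_a\subseteq3E_{a^*},\qquad s_0(\beta-\ell)(a)\leq(\beta-\ell)(a^*)+\kappa\beta(a^*)
\end{equation}
for every affine minorant $\ell$. Taking $\ell=\ell_{a^*}$ in (C3), we see that $a$ and $a^*$ lie in a common cell if $\kappa$ is small. By \eqref{eq:central} and \eqref{eq:supported}, the numbers $\beta(a)$, $\beta(a^*)$ and $G(a^*)$ are then comparable, with constants depending only on $d$. Consequently, for small $\kappa$, the point $a^*$ and the set $V_a=\kappa E_a$ satisfy $a^*+V_a\subseteq I$, (i) and (iii).

\emph{Step 4. Counting.} For good $a$ put
\[
H_a=\{x\in F+a^*+V_a\mid\phi(x)\geq(1-\kappa)G(a^*)\},\qquad Z_a=H_a-a^*/2+V_a.
\]
We claim that $a_1$ and $a_2$ lie in a common cell if $Z_{a_1}$ meets $Z_{a_2}$. Let $x_i\in H_{a_i}$ give a common point, and let $p_i\in F$ satisfy $x_i\in p_i+a_i^*+V_{a_i}$. Put $c=(a_1^*+a_2^*)/2$ and $\Sigma=\beta(a_1^*)+\beta(a_2^*)$. Both $x_1-p_2$ and $x_2-p_1$ belong to $c+2\kappa(E_{a_1}+E_{a_2})$. By \eqref{eq:star}, we have $\beta\leq\frac32\Sigma$ on $c+\frac{s_0}6(E_{a_1}+E_{a_2})$. Therefore
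\[
(1-\kappa)G(a_1^*)\leq\phi(x_1)\leq G(x_1-p_2)\leq\beta(c)+18\kappa\Sigma/s_0,
\]
and likewise for $a_2^*$. It follows that $\sum_i(\beta-\ell_c)(a_i^*)=\Sigma-2\beta(c)\leq C(d)\kappa\Sigma$. For small $\kappa$, the claim now follows from \eqref{eq:star} and (C3).

Choose a maximal family of good points $a_k$, no two of which lie in a common cell. The sets $Z_{a_k}$ are disjoint, non-empty open subsets of $B+2I$. Every good point shares a cell with some $a_k$, so it lies in $a_k+2C_0E_{a_k}$ by \eqref{eq:central}. The central regular points have measure at least $|I|/2$. Those outside these sets are not supported, so they have measure less than $|I|/4$. Hence $\sum|V_{a_k}|\geq c(d)|I|$, while $\sum|Z_{a_k}|\leq|B+2I|$. For some $a=a_k$ we thus have $|H_a+V_a|\leq C|V_a|$. A maximal disjoint family of sets $x+V_a/2$ with $x\in H_a$ now gives (ii).
\end{proof}

\section{A priori estimates}\label{sec:est}

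\subsection{A maximum principle}
Let $g$ be upper semicontinuous near $a\in\C^d$ and finite at $a$. We call $\zeta\in\C^d$ a \emph{frequency} of $g$ at $a$ if
\[
g(a+h)\leq g(a)-\im(\zeta\cdot h)+O(|h|^2),\qquad h\to0.
\]
Step 2 of the next proof is a version of Bony's propagation argument \cite{Bony}.

\begin{lemma}\label{lem:max}
Let $R\neq0$ be a polynomial, let $F,O\subseteq\R^d$ be closed with $0\in F$, and let $\kappa\in(0,1/2)$. Assume that:
\begin{itemize}
\item[(1)] $R$ is real-rooted along every normal of $\R^d\setminus F$;
\item[(2)] for every real zero $\theta$ of $R$, the space $\Lambda(R^\theta)^\perp$ contains an exit direction for $(F,O)$.
\end{itemize}
Then there is no plurisubharmonic function $\Phi$ on $\C^d$ such that, with $\Phi_0(z)=\Phi(z)-50|\im z|^2$:
\begin{itemize}
\item[(3)] $\Phi_0\leq2$, $\Phi_0(0)\geq1$, and the set $\{\re z\mid\Phi_0(z)>1-\kappa\}$ is bounded and has distance at least $1/4$ from $O$;
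\item[(4)] $R(\zeta)=0$ for every frequency $\zeta$ of $\Phi$ at a point $z$ with $\Phi_0(z)>1-\kappa$ and $\dist(\re z,F)<1/4$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\Phi$ exists. For $a\in\C^d$ with $|\re a|<1/4$ put
\[
g(a)=\max\Big\{50|\im a|^2+1-\kappa,\ \sup_{x\in F}\Phi(x+a)\Big\}.
\]
By (3), the supremum may be restricted to a fixed compact set, so $g$ is upper semicontinuous. Let $\mathcal G$ be the set of frequencies of $g$ at the points $a$ with $g(a)>50|\im a|^2+1-\kappa$. This set is non-empty, because $g(a)-50|\im a|^2-50|a|^2$ has a maximum, of value at least $1$, in $|a|<1/5$.

\emph{Step 1. The frequencies lie over real zeros.} Let $\zeta=\xi+i\eta\in\mathcal G$ be a frequency at $a$, and choose $x\in F$ with $g(a)=\Phi(x+a)$. Then $\zeta$ is a frequency of $\Phi$ at $x+a$, so $R(\zeta)=0$. For $x'\in F$ near $x$ we have $g(a)\leq g(a+x-x')$, whence $\eta\cdot(x'-x)\geq-C|x'-x|^2$. Thus $\eta$ is zero or a normal of $\R^d\setminus F$. By (1), $R$ vanishes on
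\[
\mathcal Y=\{\xi+\sigma\eta\mid\xi+i\eta\in\mathcal G,\ \sigma\in\R\}.
\]
Choose $\theta_0=\xi_0+\sigma\eta_0\in\mathcal Y$ at which the multiplicity $\mu$ of $R$ is smallest. Here $\zeta_0=\xi_0+i\eta_0\in\mathcal G$ is a frequency at some point $a_0$. The derivatives $\partial^\alpha R$ with $|\alpha|=\mu-1$ vanish on $\mathcal Y$. The real vectors annihilated by all their gradients at $\theta_0$ form the space $\Lambda(R^{\theta_0})$. Let $w\perp\Lambda(R^{\theta_0})$ be an exit direction. Taylor's formula gives $|w\cdot(\theta-\theta_0)|\leq C|\theta-\theta_0|^2$ for $\theta\in\mathcal Y$ near $\theta_0$. With $e=(\sigma+i)w$, normalized so that $|e|=1$, we obtain
\begin{equation}\label{eq:conormal}
w\cdot\eta_0=0,\qquad|\im((\zeta-\zeta_0)\cdot e)|\leq C|\zeta-\zeta_0|^2\quad\text{for $\zeta\in\mathcal G$ near $\zeta_0$}.
\end{equation}

\emph{Step 2. Propagation in the direction $e$.} Put $\tilde g(h)=g(a_0+h)-g(a_0)+\im(\zeta_0\cdot h)$. Fix $C$ such that \eqref{eq:conormal} holds and $\tilde g(h)\leq C|h|^2$ near $0$. We claim that $\tilde g(se)\leq0$ for small real $s$. Write $h=se+h'$ with $h'\perp e$ in $\R^{2d}$. For small $r,\eps>0$ let
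\[
\Psi(h)=(2C+72C^3s)|h'|^2+\eps s+4C(s-r/2)_+^2,\qquad 0\leq s\leq r,\ |h'|\leq r.
\]
Then $\tilde g\leq\Psi$ on the boundary of this cylinder. A positive maximum of $\tilde g-\Psi$ would yield an element of $\mathcal G$ near $\zeta_0$. At the maximum point, \eqref{eq:conormal} would give
\[
\partial_s\Psi\leq C|\nabla\Psi|^2\leq\tfrac12\partial_s\Psi+36C^3|h'|^2.
\]
This contradicts $\partial_s\Psi\geq72C^3|h'|^2+\eps$. Hence $\tilde g\leq\Psi$. Letting $\eps\to0$ and repeating the argument for $-e$ proves the claim.

\emph{Step 3. Propagation in the direction $w$.} Choose $x_0\in F$ with $g(a_0)=\Phi(x_0+a_0)$. After a change of sign, we may assume that $x_0+[0,\infty)w$ is the half-line given by the exit property. The function
\[
k(z)=\Phi(x_0+a_0+zw)-g(a_0)+\im(z\,\zeta_0\cdot w),\qquad z\in\C,
\]
is subharmonic, $k(0)=0$, and $k(z)\leq C|z|^2$ near $0$. Suppose that $x_0+[0,l]w\subseteq F$ with $l>0$. By Step 2 and $w\cdot\eta_0=0$, we have $k\leq0$ on a parallelogram
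\[
\{s_1+(\sigma+i)s_2\mid0\leq s_1\leq l,\ |s_2|\leq r/2\}.
\]
If $k$ were negative in its interior, Hopf's lemma would give $k\leq-cs_1$ there near $0$. The mean of $k$ over a small circle of radius $\rho$ about $0$ would then be at most $-c'\rho+C\rho^2<0$, which is impossible. By the maximum principle and upper semicontinuity, $k=0$ on the parallelogram.

Thus $\Phi_0(x_0+a_0+lw)>1-\kappa$ for every $l\geq0$ with $x_0+[0,l]w\subseteq F$. Either $l$ can be taken arbitrarily large, or it can be chosen with $x_0+lw\in O$. Both contradict (3).
\end{proof}

\subsection{The estimates}
For an open set $Z$ and $v\in\mathscr{E}(Z)$ we put
\[
[v]_Z=\sup\{|\widehat{\varphi v}(\xi)|\mid\xi\in\R^d,\ \varphi\in\mathscr{D}(Z),\ \operatorname{diam}\supp\varphi\leq1,\ \|\varphi\|_{C^{d+1}}\leq1\}.
\]

\begin{proposition}\label{prop:est}
Let $X\subsetneq\R^d$ be open, let $L\subset X$ be compact, and let $0<s<s'$. Put $Z=\{x\in\R^d\mid d_X(x)<s\}$ and $Y=\{x\in\R^d\mid d_X(x)<s'\}$. Call $v\in\mathscr{E}(Y)$ \emph{admissible} if $|P(D)v|\leq1$ on $Y$ and $|v|\leq1$ on $Y\setminus L$.
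\begin{itemize}
\item[(a)] If {\rm(N)} and {\rm(M)} hold for $\cL(P)$, then there is $C$ such that $[v]_Z\leq C$ for all admissible $v$.
\item[(b)] Let {\rm(N)} and {\rm(M)} hold for $\cL_a(P)$. There is $\eps>0$ such that the following holds for every $\eta>0$ and all $T\geq T(\eta)$. If $v_0,\dots,v_n$ are admissible and
\[
\Delta v_k=T_k^2v_{k+1},\quad T\leq T_k\leq10^4T,\qquad|v_0|,|v_n|\leq1,\qquad|v_k|\leq e^{\eps T},
\]
then $[v_k]_Z\leq e^{\eta T}$ for all $k$.
\end{itemize}
\end{proposition}

\begin{proof}
We treat both parts together; in (a) the family $(v_k)$ consists of the single function $v$. Choose $\delta>0$ with $4\delta<\min\{1,s,s'-s,\min_Ld_X\}$ and a cube $I\subset B(0,\delta)$ centered at $0$. Put $F_*=\{d_X\leq(s+s')/2\}$. For $x\in F_*+I$ define
\[
\phi(x)=\sup\Big\{M\geq1/\delta\ \Big|\ \max_k[v_k]_{B(x,1/M)}\geq e^M\Big\},\qquad\sup\emptyset=0,
\]
and put $\phi=0$ elsewhere. Then $\phi$ is bounded and vanishes outside $L+B(0,\delta)$. Let $M\geq1/\delta$, and let $\varphi\in\mathscr{D}(F_*+I)$ have a support of diameter at most $1$ on which $\phi<M$. A partition of unity gives
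\begin{equation}\label{eq:local}
|\widehat{\varphi v_k}(\xi)|\leq CM^Ce^M\|\varphi\|_{C^{d+1}},\qquad\xi\in\R^d.
\end{equation}

\emph{Step 1. Normalization.} Suppose that the assertion fails. In (a), \eqref{eq:local} yields a sequence of functions with $\sup_Z\phi_j\to\infty$. In (b), we take $\eps=1/j$. We find $\eta_j>0$ and families with $T=T^{(j)}$ as large as we please such that $\sup_Z\phi_j\geq\eta_jT/2$ and $\phi_j\leq T/j$.

Note that $Z\subseteq F_*+a$ for all $a\in I$. We apply Lemma \ref{lem:cover} to $\phi_j$ and $F_*$, with $\tau=1$ in (a) and $\tau=T$ in (b). This gives $a_j$, $V_j$ and $t_j$. Put $\Theta_j=t_j$ in (a) and $\Theta_j=T/t_j$ in (b). Then $\Theta_j\to\infty$. In (b) we have $\Theta_j\leq2/\eta_j$, so we may take $T$ so large that $t_j\geq\Theta_j^{m}$. By John's theorem there are symmetric positive definite matrices $B_j$ with
\begin{equation}\label{eq:john}
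B(0,1)\subseteq B_j^{-1}V_j\subseteq B(0,\sqrt d),\qquad\|B_j\|\leq\delta,\qquad\|B_j^{-1}\|\leq C\log^2\Theta_j.
\end{equation}

Choose $x_j\in F_*+a_j$ with $\phi_j(x_j)>t_j-1$, and introduce the coordinates $x=x_j+B_jy$. Let $F_j$, $O_j$ and $H_j$ denote, in these coordinates, the sets $F_*+a_j$, $\R^d\setminus X$ and the set in Lemma \ref{lem:cover}(ii). We pass to subsequences without further mention, and assume that these sets converge to $F$, $O$ and $H$. Then $0\in F$ and $\dist(H,O)\geq1$. The set $H$ is bounded, since each $H_j$ is covered by a fixed number of balls of radius $\sqrt d$.

\emph{Step 2. The limit function.} Choose cut-off functions $\chi_j$ with uniformly bounded derivatives, equal to $1$ on $F_j+B(0,1/2)$ and supported in $F_j+B(0,1)$. For a vector $\xi_j\in\R^d$ to be chosen, put
\[
U_{j,k}(z)=\int e^{-50t_j(z-y)^2}\chi_j(y)\,e^{-i\xi_j\cdot B_jy}\,v_k(x_j+B_jy)\,dy,\qquad
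\Phi_j=\frac1{t_j}\log\max_k|U_{j,k}|.
\]
We can choose $\xi_j$ so that $\Phi_j(0)\geq1-o(1)$. Indeed, for some $k$ there is a normalized test function $\varphi$, supported in $B(x_j,1/(t_j-1))$, with $\sup|\widehat{\varphi v_k}|\geq e^{t_j-2}$. On its support we have $\chi_j=1$ and $t_j|y|^2=o(1)$. Hence $\varphi=\psi\chi_je^{-50t_jy^2}$ with $\|\widehat\psi\|_{L^1}\leq t_j^C$, and the convolution theorem gives the required $\xi_j$.

On $\supp\chi_j$ we have $\phi_j\leq2t_j$, and $\phi_j<(1-\kappa)t_j$ outside $H_j$. By \eqref{eq:local} and a partition of unity at scale $1/t_j$, the functions $\Phi_j$ are locally uniformly bounded above. By \cite[Theorem 4.1.9]{H1}, they converge in $L^1_{\rm loc}$ to a plurisubharmonic function $\Phi$. The same estimate shows that
\[
\Phi_0(0)\geq1,\qquad\Phi_0(z)\leq\max\{1-\kappa,\ 2-50\dist(\re z,H)^2\}.
\]
This gives condition (3) of Lemma \ref{lem:max}.

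\emph{Step 3. The equation.} Let $R_j(\zeta)=c_jP(\xi_j+t_jB_j^{-1}\zeta)$, where $c_j>0$ and $\|R_j\|=1$. The terms of degree $m$ show that $c_j$ is bounded. We may assume that $R_j\to R$. Locally uniformly in $\{\dist(\re z,F)<1/4\}$ we have
\begin{equation}\label{eq:error}
|R_j(D/t_j)U_{j,k}(z)|\leq e^{t_j(50|\im z|^2+o(1))}.
\end{equation}
Here we use $|P(D)v_k|\leq1$. The terms containing derivatives of $\chi_j$ are estimated by \eqref{eq:local} and $2-50/16<0$.

We verify condition (4), which is an asymptotic form of Zerner's theorem \cite{Zer}. Let $z$ and $\zeta$ be as in (4). There is a quadratic function $\Psi$ with differential $h\mapsto-\im(\zeta\cdot h)$ at $z$ such that $\Phi-\Psi$ has a strict local maximum at $z$. By Hartogs' lemma, $\Phi_j-\Psi$ has a maximum over a fixed ball about $z$ at points $z_j\to z$ with $\Phi_j(z_j)\to\Phi(z)$. Let $k=k_j$ maximize $|U_{j,k}(z_j)|$, and put
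\[
f_j(h)=U_{j,k}(z_j+h/t_j)/U_{j,k}(z_j).
\]
Then $f_j(0)=1$ and $|f_j(h)|\leq(1+o(1))|e^{i\zeta\cdot h}|$ locally uniformly. By Liouville's theorem, $f_j\to e^{i\zeta\cdot h}$. By \eqref{eq:error} we have $R_j(D)f_j(0)\to0$, and so $R(\zeta)=0$.

In (b) we also need that
\begin{equation}\label{eq:freq}
T/2\leq|\xi_j|\leq2\cdot10^4\,T.
\end{equation}
Apply the preceding argument at a maximum point of $\Phi_0(z)-50|z|^2$. Since $|v_0|,|v_n|\leq1$, we have $0<k<n$. The functions $f_j^\pm(h)=U_{j,k\pm1}(z_j+h/t_j)/U_{j,k}(z_j)$ are locally uniformly bounded, and $|f_j^\pm(0)|\leq1$. By \eqref{eq:john}, $t_j\|B_j^{-1}\|=o(T)$. Arguing as for \eqref{eq:error}, we obtain from the equations for $\Delta v_{k-1}$ and $\Delta v_k$ that
\[
-|\xi_j|^2f_j^-(0)=T_{k-1}^2+o(|\xi_j|^2+T^2),\qquad-|\xi_j|^2=T_k^2f_j^+(0)+o(|\xi_j|^2+T^2).
\]
This proves \eqref{eq:freq}.

\emph{Step 4. The geometry.} There are $Q_j\in\cL$ and $\alpha>0$ with $\|P_{\xi_j,t_j}-Q_j\|\leq C\Theta_j^{-\alpha}$. In (a) this is \eqref{eq:rate}. In (b) it follows from \eqref{eq:rate} and \eqref{eq:freq}, because the lower order terms of $P$ contribute $O(|\xi_j|^{m-1}/t_j^m)=O(1/\Theta_j)$. The distortion in \eqref{eq:john} is only logarithmic in $\Theta_j$. Hence $R$ is also the limit of the normalized polynomials $Q_j\circ B_j^{-1}$.

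By Lemma \ref{lem:normals}(ii), each normal of $\R^d\setminus F_j$ has the form $B_jN$ with $N$ a normal of $X$. By (N), the polynomial $Q\circ B_j^{-1}$ is real-rooted along it for every $Q\in\cL$. Passing to the limit gives condition (1).

Finally, let $\theta$ be a real zero of $R$, and put $\Lambda=\Lambda(R^\theta)\neq\R^d$. If all normals of $\R^d\setminus F$ lie in $\Lambda$, then every non-zero vector in $\Lambda^\perp$ is an exit direction, by Lemma \ref{lem:normals}(i). Suppose that some normal does not lie in $\Lambda$. By a diagonal argument, $R^\theta$ is a limit of normalized polynomials $Q_j'\circ B_j^{-1}$ with $Q_j'\in\cL$. Lemma \ref{lem:direction} gives unit vectors $w_j\to w\in\Lambda^\perp$ such that $\cL$ contains a multiple of a positive power of $B_jw_j\cdot\zeta$. By (M) and Lemma \ref{lem:normals}(iii), $w_j$ is an exit direction for $(F_j,O_j)$. So $w$ is an exit direction for $(F,O)$.

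Thus condition (2) holds as well, which contradicts Lemma \ref{lem:max}.
\end{proof}

If $X$ satisfies (N) and $N$ is a normal of $X$, then the half-spaces with normal $\pm N$ satisfy (N) and (M). We may apply Proposition \ref{prop:est} to such a half-space containing $L$. The proposition therefore also holds for every compact set $L\subset\R^d$ and the pairs
\begin{equation}\label{eq:half}
Z=\{\pm x\cdot N>c_2\},\qquad Y=\{\pm x\cdot N>c_1\},\qquad c_1<c_2.
\end{equation}
If $X$ is not a cylinder, its normals span $\R^d$ by Lemma \ref{lem:normals}(i). In that case we have the following fact.
\begin{itemize}
\item[$(*)$] For each compact set $K\subset X$ there are finitely many pairs $(Z,Y)$, as in Proposition \ref{prop:est} or \eqref{eq:half}, such that the sets $Y$ do not meet $K$ and the sets $Z$ cover the complement of a compact subset $K'$ of $X$.
\end{itemize}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

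\subsection{Concentrated zero solutions}
The necessity of (N) and (M) in all parts of the theorem rests on the following construction. We write $x=(x',x_d)$ and $\zeta=(\zeta',\zeta_d)$.

\begin{lemma}\label{lem:beams}
Suppose that {\rm(N)} or {\rm(M)} fails for $\cL$. Then there is a compact set $K\subset X$ such that for every compact set $K'\subset X$ there are
\begin{itemize}
\item an open ball $\mathcal Q$ of polynomials of degree at most $m$, centered in $\cL$,
\item open sets $\omega\Subset X$ and $\Gamma$ with $\partial\omega\subseteq\Gamma\cup\inte K$,
\item a compact set $A\subset\omega\setminus K'$ and constants $c,C>0$,
\end{itemize}
with the following property. For all $\tilde Q\in\mathcal Q$ and $t\geq C$ there is a measure $\mu$ on $\{\tilde Q=0,\ |\zeta|\leq C\}$, of total variation at most $e^{Ct}$, such that $b(x)=\int e^{itx\cdot\zeta}d\mu(\zeta)$ satisfies
\[
\max_A|b|\geq1,\qquad\sup_\Gamma|b|\leq e^{-ct}.
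\]
\end{lemma}

By the interpolation inequalities for derivatives, each fixed derivative of $b$ is then $O(e^{-ct/2})$ on compact subsets of $\Gamma$.

\begin{proof}
Let $Q\in\cL$, and suppose that $Q(0,\cdot\,)\not\equiv0$ vanishes at $\lambda_0$. Choose $\gamma\in(0,1/2]$ and $\rho>0$ such that $Q\neq0$ for $|\zeta'|\leq2\rho$ and $|\zeta_d-\lambda_0|=\gamma$. For $\tilde Q$ near $Q$, let $\lambda_\nu(\zeta')$ be the zeros of $\tilde Q(\zeta',\cdot\,)$ inside this circle. For $\alpha>0$ put
\[
b(x)=\int_{\xi'\in\R^{d-1},\,|\xi'|\leq\rho}e^{-t\xi'^2/(4\alpha)}\sum_\nu e^{it(x'\cdot\xi'+x_d\lambda_\nu(\xi'))}\,d\xi'.
\]
The integrand is holomorphic in $\xi'$. Shifting the contour by $2i\alpha x'$ gives
\begin{equation}\label{eq:beam}
b(0)\geq ct^{-(d-1)/2},\qquad|b(x)|\leq Ce^{t(-\alpha|x'|^2-x_d\im\lambda_0+\gamma|x_d|)}\quad\text{if }2\alpha|x'|\leq\rho.
\end{equation}
In the first two cases below we use $t^db$.

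\emph{Case 1: {\rm(M)} fails.} We may assume that $Q$ is a multiple of $\zeta_d^k$ and that the minimum principle fails on a segment parallel to $e_d$. Translate the segment so that a minimum point of $d_X$ on it moves towards a nearest boundary point. The translates stay in $X$ until this point reaches $\partial X$, and their endpoints stay in the interior of a fixed compact set $K\subset X$. Given $K'$, one of these translates contains a point outside $K'$, which we take as the origin. Let $\omega$ be a thin cylinder around this translate and let $A=\{0\}$. Now use \eqref{eq:beam} with $\lambda_0=0$, $\alpha=\rho=1$ and $\gamma$ small.

\emph{Case 2: some $Q(\tau N)\not\equiv0$ has a zero with $\im\tau>0$.} By the invariance of $\cL$, we may assume that $N=e_d$ is a normal at $0\in\partial X$ and that $\lambda_0=i$. For large $\alpha$, the set $X$ contains all small $x$ with $x_d<-\alpha|x'|^2/4$. Fix a small $h>0$, and for small $\delta>0$ put
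\[
\omega=\{-h<x_d<\delta-\alpha|x'|^2/2\},\qquad A=\{0\}.
\]
On the curved part of $\partial\omega$, the exponent in \eqref{eq:beam} is at most $-t\delta/2$. Translate $b$, $\omega$ and $A$ by $-2\delta e_d$. Then $\omega\Subset X$. As $\delta\to0$, the flat part of $\partial\omega$ stays in the interior of a fixed compact set $K\subset X$, while $A$ leaves every $K'$.

\emph{Case 3: {\rm(N)} fails and Case 2 does not occur.} We may assume that $-e_d$ is a normal, and that $Q(-\tau e_d)\not\equiv0$ has a zero with $\im\tau<0$. Let $q$ be an irreducible factor of $Q$ vanishing there. For real $\xi$ and any normal $N$, the polynomial $q(\xi+\tau N)$ vanishes identically or has no zeros with $\im\tau>0$. This holds for generic $\xi$ by assumption, and hence for all $\xi$ by Hurwitz's theorem. In particular, $q$ and its conjugate polynomial $\bar q$ are coprime.

Let $Q_0$ be the square-free part of $Q$. Let $r(\zeta')\not\equiv0$ be the product of the resultants, with respect to $\zeta_d$, of the pairs $(q,\bar q)$ and $(Q_0,\partial_dQ_0)$. Suppose that $r(\zeta')\neq0$ and $q(\zeta',\lambda)=0$. Then $\im\lambda>0$ if $\zeta'$ is real. Moreover, for every unit normal $N$,
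\begin{equation}\label{eq:sign}
\im\lambda\geq\sigma N_d\qquad\text{if }\im\zeta'=\sigma N',\ \sigma\geq0.
\end{equation}
Indeed, equality with $\sigma>0$ means that $q(\xi+i\sigma N)=0$ for a real $\xi$. This forces $q(\xi)=0$ and thus $r(\xi')=0$. By continuity in $\sigma$, the inequality is therefore strict if $r$ has no zeros on $\xi'+i[0,\infty)N'$. Such $\xi'$ are dense, and \eqref{eq:sign} follows.

Choose the origin in $X$ and $\delta>0$ with $d_X(0)>4\delta$, and put $K=\overline{B(0,3\delta)}$. Multiplying $r$ by a constant and by powers of $\sin(\gamma\zeta_i)/\zeta_i$ with $\gamma$ small, we obtain an entire function $f\not\equiv0$ with
\[
|f(\zeta')|\leq e^{\delta|\im\zeta'|}/(1+|\zeta'|).
\]
Given $K'$, fix $h>0$ with $x_d<h$ on $K'$. Let $\eps=e^{-\delta\sigma}$ be small. Choose $\psi\in\mathscr{D}(\C^{d-1}\setminus\{r=0\})$ equal to $1$ near the compact set $\{|\im\zeta'|\leq\sigma,\ |f|\geq\eps\}$. For $\tilde Q$ near $Q$ and $\zeta'$ near $\supp\psi$, let $\lambda_1,\dots,\lambda_n$ be those zeros of $\tilde Q(\zeta',\cdot\,)$ that are close to the zeros of $q(\zeta',\cdot\,)$. For $0\leq l<n$ put
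\[
b_l(x)=\int_{\R^{d-1}}\psi(\xi')f(\xi')^{\lceil t\rceil}\sum_\nu\lambda_\nu^l\,e^{it(x'\cdot\xi'+x_d\lambda_\nu)}\,d\xi'.
\]

By Stokes' theorem we may shift the contour by $iy$ for $|y|\leq\sigma$. The error term is an integral over points where $|f|\leq\eps$. We obtain $|b_l(x)|\leq C(2\eps)^t$ in the following three parts of $\{x_d\geq0\}$.
\begin{itemize}
\item For $|x|\geq\rho$, with $\rho=\rho(\eps)$ large. Take $y=c_1x'/|x'|$, or $y=0$ if $x'=0$. Here $c_1>0$ is so small that $\im\lambda_\nu\geq c_1$ for $\zeta'\in\supp\psi$ with $|\im\zeta'|\leq c_1$.
\item For $|x|\leq\rho+1$ and $x\cdot N\geq2\delta$, where $N$ is a unit normal. Take $y=\sigma N'$ and use \eqref{eq:sign}, with $\tilde Q$ sufficiently close to $Q$.
\item For $x_d=0$ and $|x'|\geq2\delta$. Take $y=\sigma x'/|x'|$.
\end{itemize}
The set $\omega=\{x_d>0,\ |x|<\rho+1,\ \sup_Nx\cdot N<3\delta\}$ is relatively compact in $X$ by Lemma \ref{lem:normals}(i). These estimates persist, with $3\eps$ in place of $2\eps$, in a neighborhood $\Gamma$ of $\partial\omega\setminus\inte K$.

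It remains to find a lower bound. Fix a closed real ball on which $f\neq0$. For $\xi'$ in this ball, $s\mapsto\sum_\nu e^{is\lambda_\nu}$ solves a monic differential equation of order $n$ with bounded coefficients, and it equals $n$ at $0$. Hence $\sum_l|\sum_\nu\lambda_\nu^le^{ith\lambda_\nu}|\geq e^{-C_1t}$. By Plancherel's theorem, $\|b_l(\cdot,h)\|_{L^2}\geq e^{-C_2t}$ for some $l$. Integration by parts gives $\|b_l(\cdot,h)\|_{L^1}\leq Ct^C$. Thus $\sup|b_l(\cdot,h)|\geq e^{-C_3t}$ for large $t$. The constants $C_1,C_2,C_3$ do not depend on $\eps$. If $3\eps<e^{-C_3}$, the supremum is attained in
\[
A=\{x_d=h,\ |x|\leq\rho,\ \sup\nolimits_Nx\cdot N\leq2\delta\},
\]
and $b=e^{C_3t}b_l$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(a)}
We have already seen that (i) implies (ii).

\subsubsection*{Sufficiency of {\rm(N)} and {\rm(M)}}
Apply Proposition \ref{prop:est}(a) to multiples of the derivatives of $v\in\mathscr{D}_L$, with a slightly larger set $Z$. By Sobolev's lemma, for each $l$ there are $k$ and $C$ such that
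\begin{equation}\label{eq:smooth}
\|v\|_{C^l(Z)}\leq C\|P(D)v\|_{C^k(Y)},\qquad v\in\mathscr{D}_L.
\end{equation}
Together with $(*)$ this gives \eqref{eq:E}, and hence (i). \hfill$\qed$

\subsubsection*{Necessity of {\rm(N)} and {\rm(M)}}
This argument applies to every open set $X$. Suppose that \eqref{eq:DK} holds and that (N) or (M) fails. Take $K$ from Lemma \ref{lem:beams} and $K'$ from \eqref{eq:DK}. For large $t$, choose $\xi$ with $|\xi|\leq t^C$ and $P_{\xi,t}\in\mathcal Q$. Then $u_t=e^{ix\cdot\xi}b$ satisfies $P(D)u_t=0$, and $|u_t(x_t)|\geq1$ for some $x_t\in A$. Along a sequence, $x_t\to x_0\in A$.

Let $\chi\in\mathscr{D}(\omega)$ equal $1$ near $A$, with $\supp\nabla\chi\subset\Gamma\cup\inte K$. Put $\varphi=\chi\,u_t(\cdot+x_t-x_0)$. Then $P(D)\varphi$ is a sum of two terms. The first is supported in $K$ and bounded by $e^{C_1t}$, and the second is $O(e^{-ct/3})$ in every $C^k$-norm. Apply \eqref{eq:DK} with $L=\overline\omega$, $l=0$, $s=c/(12C_1)$ and $\eps=e^{-2C_1t}$. We get
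\[
1\leq|\varphi(x_0)|=|\langle E,P(D)\varphi\rangle|\leq C(e^{-C_1t}+e^{-ct/6}),
\]
which is false for large $t$. \hfill$\qed$

\subsection{Proof of Theorem \ref{thm:main}(b)}
As in \cite[Section 9.1]{H1}, we represent analytic functionals by harmonic functions of $(x,y)\in\R^d\times\R$. By a \emph{potential} we mean the Newton potential $U$ of a compactly supported distribution on $\R^{d+1}$ that is even in $y$. We say that $U$ \emph{descends to $h$ outside $K$} if its restriction to large $y$ extends harmonically to $(\R^d\setminus K)\times(h,\infty)$. Consider the following property of $X$.
\begin{itemize}
\item[(D)] For every compact set $K\subset X$ there is a compact set $K'\subset X$, empty if $K$ is empty, such that for every compact set $L\subset X$ there is $\eps>0$ for which the following holds. Let $|h|\leq\eps$, and let the potential $U$ descend to $\eps$ outside $K$ and to $h$ outside $L$. If $P(D_x)U$ descends to $h$ outside $K$, then $U$ descends to $h$ outside $K'$.
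\end{itemize}

\begin{lemma}\label{lem:D}
If {\rm(D)} holds, then $\check P(D)$ is surjective on $\mathscr{A}(X)$.
\end{lemma}

\begin{proof}
Choose a compact exhaustion $\emptyset=K_0=K_1\subset K_2\subset\cdots$ of $X$ with $K_j\cup K_j'\subseteq\inte K_{j+1}$, such that no component of $\R^d\setminus K_j$ is relatively compact in $X$. Let $\eps_j$ be given by (D) for $K=K_j$ and $L=K_{j+2}$. A given function in $\mathscr{A}(X)$ extends to an even harmonic function on
\[
\Omega=\bigcup_j\inte K_j\times(-\rho_j,\rho_j)
\]
for some decreasing sequence with $0<\rho_{j+1}\leq\eps_j$. Define $\Omega'$ in the same way, with $\rho_{j+2}/2$ in place of $\rho_j$. Write $\mathcal H(\Omega)$ for the Fr\'echet space of even harmonic functions on $\Omega$, and put
\[
\mathcal F=\{(v,f)\in\mathcal H(\Omega')\times\mathcal H(\Omega)\mid\check P(D_x)v=f\text{ on }\Omega'\}.
\]
It suffices to show that the projection $\pi:\mathcal F\to\mathcal H(\Omega)$ is surjective.

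Let $\mu\in\mathscr{E}'(\Omega)$ and $\nu\in\mathscr{E}'(\Omega')$ be even. Suppose that $\supp\nu\subseteq K_n\times\R$ and that $P(D_x)\mu-\nu$ annihilates $\mathcal H(\Omega)$. We claim that the functional $\mu$ on $\mathcal H(\Omega)$ is carried by
\[
S_n=\bigcup_{0\leq j<n}K_{j+2}\times[-\rho_{j+3}/2,\rho_{j+3}/2]\subset\Omega.
\]
Let $U$ be the potential of $\mu$. It descends to $\eps_j$ outside $K_j$. For large $y$, the function $P(D_x)U$ is the potential of $\nu$. Hence it descends to $\rho_{j+3}/2$ outside $K_j$, and to every height outside $K_n$.

We use downward induction on $j$. Let $j\geq n$, and suppose that $U$ extends to an even harmonic function on $(\R^d\setminus K_{j+2})\times\R$, as it does for large $j$. By (D), it descends to $-\eps_j$ outside $K_{j+1}$. Every component of $\R^d\setminus K_{j+1}$ meets $\R^d\setminus K_{j+2}$, so this extension is even for $|y|<\eps_j$. By reflection, it continues to $(\R^d\setminus K_{j+1})\times\R$. Next, for $j=n-1,\dots,0$, property (D) shows that $U$ descends to $\rho_{j+3}/2$ outside $K_{j+1}$.

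We have obtained a harmonic function $\tilde U$ on the complement of $S_n$ which equals $U$ outside a compact subset of $\Omega$. If $\chi\in\mathscr{D}(\Omega)$ equals $1$ near $S_n$, then $\mu=\Delta U$ and $\Delta((1-\chi)\tilde U)$ agree on $\mathcal H(\Omega)$. This proves the claim. The case $\nu=0$, $n=0$ shows that the transpose $\pi'$ is injective.

Let $p(v,f)=\sup_{S'}|v|+\sup_{S''}|f|$, where $S'\subset\Omega'$ and $S''\subset\Omega$ are compact. Let $\mathcal M$ be the space of all $\mu\in\mathcal H(\Omega)'$ for which the dual norm $p^*(\pi'\mu)$ is finite. For such $\mu$, the Hahn--Banach theorem gives $\mu(f)=\nu(v)+\mu_1(f)$ on $\mathcal F$, with measures $\nu$ on $S'$ and $\mu_1$ on $S''$. After symmetrization, the claim applies to $\mu-\mu_1$. Hence there is a single compact set $S\subset\Omega$ such that the norm $\|\mu\|_S^*$, dual to the supremum over $S$, is finite for all $\mu\in\mathcal M$.

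Let $S^+\subset\Omega$ be a compact neighborhood of $S$. The space $\mathcal M$ is complete for $\|\mu\|^*_S+p^*(\pi'\mu)$ and for $\|\mu\|^*_{S^+}+p^*(\pi'\mu)$, so these norms are equivalent. The unit ball of $\|\cdot\|_S^*$ is compact for $\|\cdot\|^*_{S^+}$, and $\pi'$ is injective. It follows that $\|\mu\|_S^*\leq Cp^*(\pi'\mu)$. Thus preimages of bounded sets under $\pi'$ are bounded, and $\pi$ is surjective by \cite[26.1]{MV}.
\end{proof}

\subsubsection*{Sufficiency of {\rm(N)} and {\rm(M)}}
We verify (D). Let $K^+\subset X$ be a compact neighborhood of $K$, empty if $K$ is empty. Let $L^+\subset X$ be a compact neighborhood of $K^+\cup L$. Let $\eps$ be small, let $U$ and $h$ be as in (D), and put $r=3\eps-h\in[2\eps,4\eps]$. Let $u$ be either of the Cauchy data $U(\cdot,3\eps)$ and $\partial_yU(\cdot,3\eps)$ of the extension over $\R^d\setminus K$. Since $\Delta_x^kU=(-1)^k\partial_y^{2k}U$, the interior estimates for harmonic functions give, for every $\rho\in(0,r)$,
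\begin{equation}\label{eq:cauchy}
\begin{aligned}
3^{-2k}|\Delta^ku|+|\Delta^kP(D)u|&\leq C(2k)!\,\rho^{-2k}&&\text{outside }K^+,\\
|\Delta^k\partial^\alpha u|&\leq C(2k)!\,\rho^{-2k}&&\text{outside }L^+,\quad|\alpha|\leq m.
\end{aligned}
\end{equation}
It suffices to show that $\sum(-1)^ky^{2k}\Delta^ku/(2k)!$ converges in $\mathscr{D}'$ on $(\R^d\setminus K')\times(-r,r)$. Its sum is then harmonic. The sum for the first datum and the $y$-primitive of the sum for the second together continue $U$ down to the height $3\eps-r=h$.

If $K=\emptyset$, take $\chi\in\mathscr{D}(\R^d)$ equal to $1$ near $L^+$. Convergence then follows from \eqref{eq:cauchy} and the inequality $\|\chi\Delta^ku\|_{L^2}\leq C\|P(D)(\chi\Delta^ku)\|_{L^2}$; see \cite[Section 10.3]{H2}.

In general, apply $(*)$ to $K^+$, and let $(Z,Y)$ be one of the resulting pairs. For large $l$ put
\[
v_k=\frac{3^{-6|k-2l|}\rho^{2k}}{C\,(2k)!}\,\Delta^ku,\qquad l\leq k\leq3l.
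\]
By \eqref{eq:cauchy}, these functions are admissible for $L^+$. They satisfy $|v_l|,|v_{3l}|\leq1$ and $|v_k|\leq3^{6l}$. Moreover, $\Delta v_k=T_k^2v_{k+1}$ with $T\leq T_k\leq10^4T$, where $T=l/(27\rho)$. If $\eps$ is small, depending only on the pairs and on $L^+$, then Proposition \ref{prop:est}(b) applies. Using it for $k=2l$ and $k=2l+1$, we get
\[
[\Delta^ku]_Z\leq C_\eta e^{\eta k}(2k)!\,\rho^{-2k}\qquad\text{for all }\eta>0.
\]
Since $\rho<r$ is arbitrary, the series converges on $Z\times(-r,r)$. \hfill$\qed$

\medskip
For the converse we use the entire functions
\[
G_T(z)=(2\pi)^{-d}e^{-Tz^2}\int_{|\theta|\leq T}e^{iz\cdot\theta}\,d\theta,\qquad T\geq1.
\]
Suppose that $\varphi\in\mathscr{D}(\R^d)$ extends holomorphically to the complex ball of radius $r$ about $x_0$, and that $|\varphi|\leq M$ on this ball and on $\R^d$. Then
\begin{equation}\label{eq:repro}
\Big|\int\varphi\,G_T(\cdot-x_0)-\varphi(x_0)\Big|\leq CMe^{-cT},
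\end{equation}
where $c$ and $C$ depend only on $r$ and $d$. Indeed, up to an error of this size we may multiply $\varphi$ by a fixed cut-off function supported in $B(x_0,r/2)$. The difference is then an integral over $|\theta|>T$ of the Fourier transform of $\varphi e^{-T(x-x_0)^2}$. Integration by parts and a small deformation of the contour near $x_0$ bound this transform by $CMe^{-cT}|\theta|^{-d-1}$.

For compact sets $K,L\subset X$ and $k\geq1$, let $\mathcal B(K,L,k)$ be the set of all $v\in\mathscr{A}(X)$ with $|v|\leq1$ on $L$ and $|\partial^\alpha v|\leq k^{|\alpha|}\alpha!$ on $K$ for all $\alpha$.

\begin{lemma}\label{lem:baire}
Let $\check P(D)$ be surjective on $\mathscr{A}(X)$. For every $K$ there are $k$ and $K'$ such that, for all $L$ and $\eta>0$, there is $C$ with
\[
\Big|\int\varphi\,G_T(\cdot-x_0)\Big|\leq Ce^{\eta T}\sup_{v\in\mathcal B(K,L,k)}\Big|\int v\,P(D)\varphi\Big|
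\]
for all $\varphi\in\mathscr{D}_L$, $x_0\in X\setminus K'$ and $T\geq1$.
\end{lemma}

\begin{proof}
Suppose not, and let $(K_k)$ be a compact exhaustion of $X$. For each $k$, the estimate with $K'=K_k$ fails for some $L_k$ and $\eta_k$. The set
\[
\Omega=\Big\{x+iy\ \Big|\ x\in X,\ |y|+|y|^2<\inf_k\big(\eta_k/2+\dist(x,X\setminus K_k)^2\big)\Big\}
\]
is a complex neighborhood of $X$. For $x_0\in X\setminus K_k$ we have $|G_T(\cdot-x_0)|\leq CT^de^{\eta_kT/2}$ on $\Omega$. Put
\[
A_k=\{f\in H^\infty(\Omega)\mid f|_X\in\check P(D)\mathcal B(K,L_k,k)\}.
\]
By surjectivity, the Banach space $H^\infty(\Omega)$ is the union of the sets $nA_k$, $n,k\geq1$. By Baire's theorem, the closure of some $A_k$ is a neighborhood of $0$. This gives the estimate for $k$, $K_k$, $L_k$ and $\eta_k$, a contradiction.
\end{proof}

\subsubsection*{Necessity of {\rm(N)} and {\rm(M)}}
Again $X$ may be any open set. Suppose that $\check P(D)$ is surjective on $\mathscr{A}(X)$ and that (N) or (M) fails for $\cL_a(P)$. Take $K$ from Lemma \ref{lem:beams}, and $k$ and $K'$ from Lemma \ref{lem:baire}. There are arbitrarily small $\sigma>0$ and unit vectors $\xi_0$ with $(P_m)_{\xi_0,\sigma}\in\mathcal Q$. For large integers $t$ and $\xi=t\xi_0/\sigma$ we then have $P_{\xi,t}\in\mathcal Q$. Put $u=e^{ix\cdot\xi}b$, so that $P(D)u=0$.

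We use Ehrenpreis cut-off functions \cite[Theorem 1.4.2]{H1}, whose derivatives of order $j\leq t+m$ are bounded by $(Ct)^j$. Let $\chi_t\in\mathscr{D}(\omega)$ be such functions, equal to $1$ on a fixed neighborhood of $A$, with $\supp\nabla\chi_t$ in a fixed compact set $\Sigma\subset\Gamma\cup\inte K$. Let $\psi_t\in\mathscr{D}_K$ be such functions, equal to $1$ on a fixed neighborhood of $\Sigma\setminus\Gamma$. For $\varphi=\chi_tu$ and $v\in\mathcal B(K,\overline\omega,k)$ we have
\[
\int v\,P(D)\varphi=\int(1-\psi_t)v\,P(D)\varphi+\int ug,\qquad g=\chi_t\check P(D)(\psi_tv).
\]
The first term is $O(e^{-ct/3})$. The derivatives of $g$ of order $t$ are bounded by $(C_1t)^{t+m}$. For small $\sigma$, integration by parts gives
\[
\Big|\int ug\Big|\leq\int|\widehat g(-\xi-t\zeta)|\,d|\mu|(\zeta)\leq t^m(C_2\sigma)^t,
\]
where $C_2$ does not depend on $\sigma$. We fix $\sigma$ so small that this is also $O(e^{-ct/3})$.

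Choose $x_t\in A$ with $|u(x_t)|\geq1$. By \eqref{eq:repro}, we have $|\int\varphi\,G_T(\cdot-x_t)|\geq1/2$ for $T=C_3t$ with $C_3$ large. Lemma \ref{lem:baire} gives $1/2\leq C_\eta e^{\eta C_3t-ct/3}$ for every $\eta>0$. This is false for small $\eta$ and large $t$. \hfill$\qed$

\subsection{Proof of Theorem \ref{thm:main}(c)}
We may assume that $X\neq\R^d$.

\subsubsection*{Sufficiency}
The preceding proofs of \eqref{eq:E} and (D) still apply on the set $\{d_X<s\}$, where $s$ depends on $K$. It remains to treat the points outside a large ball. For \eqref{eq:E}, this is done by the same condition for $\R^d$.

For (D), let $K^{++}$ be a compact neighborhood of $K^+$. Apply Lemma \ref{lem:baire} to $\R^d$ and $K^{++}$, obtaining $k$ and a ball $K'\supseteq K^{++}$. Let $u$ be as in \eqref{eq:cauchy}, and modify it inside $K^+$ so that it is smooth on $\R^d$. Put $\varphi=\chi\Delta^lu$, where $\chi\in\mathscr{D}(\R^d)$ equals $1$ near $L^+\cup K^{++}$. Let $\psi_l\in\mathscr{D}_{K^{++}}$ be Ehrenpreis cut-off functions of order $2l$, equal to $1$ near $K^+$. For $v\in\mathcal B(K^{++},\supp\chi,k)$, the estimates \eqref{eq:cauchy} give
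\[
\Big|\int v\,P(D)\varphi\Big|\leq\Big|\int\Delta^l(\psi_lv)\,P(D)u\Big|+C(2l)!\,\rho^{-2l}\leq C(C_1l)^{2l}+C(2l)!\,\rho^{-2l}.
\]
Here $C_1$ depends only on $K^+$, $K^{++}$ and $k$. Hence the second term dominates if $\eps$ is small.

In a fixed complex neighborhood of $L^+\setminus K'$ we have $|\Delta^lu|\leq C_2^{l+1}(2l)!$. Use \eqref{eq:repro} and Lemma \ref{lem:baire} with $T=C_3l$ and $C_3$ large. We obtain $|\Delta^lu|\leq C_\eta e^{\eta l}(2l)!\,\rho^{-2l}$ on $L^+\setminus K'$ for every $\eta>0$. Outside $L^+$ this bound holds by \eqref{eq:cauchy}. Thus (D) holds, and Lemma \ref{lem:D} applies. \hfill$\qed$

\subsubsection*{Necessity}
The necessity of (N) and (M) has been shown for all open sets. By Langenbruch's theorem \cite{L04b}, an operator that is surjective on $\mathscr{A}(X)$ for some non-empty open set $X$ is surjective on $\mathscr{A}(\R^d)$.

Finally, let $X$ satisfy \eqref{eq:E}. Choose normals $N_1,\dots,N_n$ that span all normals of $X$, and put $\Sigma_\lambda=\{x\mid\max_i|x\cdot N_i|<\lambda\}$. After a translation, $\Sigma_\lambda\subseteq X$ for some $\lambda>0$, by Lemma \ref{lem:normals}(i). This set $\Sigma_\lambda$ satisfies \eqref{eq:E}, by \eqref{eq:E} for $X$ and by \eqref{eq:smooth} for the pairs \eqref{eq:half}. For convex sets, \eqref{eq:E} is equivalent to the Phragm\'en--Lindel\"of condition of \cite[Section 4]{MTV}. That condition is invariant under dilations of the set, as one sees by multiplying the plurisubharmonic functions in it by a constant. Hence every $\Sigma_\lambda$ satisfies \eqref{eq:E}.

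Given a compact set $K\subset\Sigma_\lambda$, the estimate \eqref{eq:smooth} bounds all derivatives of $v$ outside $\Sigma_{2\lambda}$. Apply \eqref{eq:E} for $\Sigma_{4\lambda}$ to $\chi v$, where $\chi=1$ on $\Sigma_{3\lambda}$ and $\supp\chi\subset\Sigma_{4\lambda}$. This gives \eqref{eq:E} for $\R^d$. \hfill$\qed$

\section{Cayley's operator}\label{sec:cayley}

We conclude with the proof of Corollary \ref{cor:cayley}. Since $P=\det$ is homogeneous, $\cL(P)$ is the closure of the set of all $P_{\xi,t}$, and it contains $\cL_a(P)$. Each of its elements is real and has degree at most one in every direction of rank one. Hence normals of rank one satisfy (N).

Let $N$ have rank at least two, say $N=A\operatorname{diag}(1,1,\ast,\dots,\ast)B$ with $A$ and $B$ invertible. For $\theta=A\operatorname{diag}(0,0,1,\dots,1)B$, the polynomial $P^\theta(\zeta)$ is a multiple of the upper left $2\times2$ minor of $A^{-1}\zeta B^{-1}$. It belongs to $\cL(P)$, and to $\cL_a(P)$ if $n\geq3$. A real translate of it restricts to a multiple of $1+\tau^2$ on $\C N$. So (N) fails if $N$ is a normal.

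Suppose that $\cL(P)$ contains a multiple of $(w\cdot\zeta)^k$. Then $k=1$, because the matrices of rank one span $\R^{n\times n}$. The approximating polynomials have zeros tending to $0$. Their gradients at these zeros are multiples of cofactor matrices of singular matrices, and so have rank at most one. Hence $w$ has rank one. Conversely, every $w$ of rank one is a multiple of $\nabla P(\theta)$ for some $\theta$ of rank $n-1$, so a multiple of $w\cdot\zeta$ lies in $\cL_a(P)$. The equivalences now follow from Theorem \ref{thm:main}.

For $X=GL_n(\R)$, the Eckart--Young theorem gives $d_X(x)=\|x^{-1}\|_{\rm op}^{-1}$ and shows that the normals are exactly the matrices of rank one. In particular, $X$ is not a cylinder. If $w$ has rank one and $c=\operatorname{tr}(x^{-1}w)$, then
\[
(x+sw)^{-1}=x^{-1}-\frac{s}{1+cs}\,x^{-1}wx^{-1}.
\]
On a segment in $X$ starting at $x$, the right-hand side is an affine function of the monotone parameter $s/(1+cs)$. Its norm is therefore largest at an endpoint. This is the minimum principle for $d_X$. \hfill$\qed$

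\end{document}
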